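# Optimal partial transport between convex domains has no singular set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study quadratic optimal partial transport between two arbitrary bounded convex domains, which may overlap. For densities bounded away from zero and infinity, the optimal map is a bi-Hölder homeomorphism between the closed active regions, with an estimate independent of the transported mass. Consequently each free boundary is $C^{1,\alpha}$ up to the fixed boundary, away from the other domain, with no exceptional set. For continuous densities every $\alpha<1$ is allowed, and the potentials are globally $W^{2,q}$ on the active regions for all $q<\infty$. Where a free boundary touches a differentiable part of the boundary of the other domain, it is Lipschitz. An example shows that it need not be differentiable there.

## 1. Introduction

Let $\Omega,\Lambda\subset\mathbb R^n$, $n\ge2$, be bounded open convex sets. Let $f,g$ vanish outside $\Omega,\Lambda$ respectively and take values in $[\kappa^{-1},\kappa]$ on them. After a dilation, $\operatorname{diam}(\Omega\cup\Lambda)\le1$. Let both domains contain balls of radius $r_0$. Fix
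$$\int\min(f,g)<m\le\min\Big(\int f,\int g\Big).$$
For smaller $m$ no mass moves.

Let $\gamma$ minimize $\int|x-y|^2d\gamma$ among nonnegative measures of mass $m$ whose marginals are at most $f$ and $g$. Denote its marginals by $f_m,g_m$. The *active regions* $U,V$ are the interiors of their supports. The *free boundary* in the source is $F=\partial U\cap\Omega$. Every statement about $F$ has a symmetric counterpart for $\partial V\cap\Lambda$.

### Previous results

For separated strictly convex domains, Caffarelli and McCann [CM] proved that $F$ is $C^{1,\alpha}$ inside $\Omega$. For overlapping strictly convex domains, Figalli [F1] proved that the optimal map is a homeomorphism $\overline U\to\overline V$ and that $F$ is $C^1$ away from the common region. He also proved that $F$ is globally $C^{0,1/2}$ [F2].

Indrei [I] improved $C^1$ to $C^{1,\alpha}$. His main theorem [I, Theorem 4.9] concerns uniformly convex $C^{1,1}$ domains. It says that, away from $\partial(\Omega\cap\Lambda)$, the set $\overline F$ is $C^{1,\alpha}$ outside an $\mathcal H^{n-2}$-$\sigma$-finite singular set. Indrei and Nurbekyan [IN] obtained the dimension bound $n-2$ with strict in place of uniform convexity. Chen and Liu [CL] removed strict convexity from the result inside $\Omega$. Chen, Liu and X.-J. Wang [CLW1] proved interior $C^{2,\alpha}$ regularity of $F$ for smoother, uniformly convex data.

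The strongest global results that I know are due to Chen, Liu and X. Wang [CLW2]. They assume $\overline\Omega\cap\overline\Lambda=\emptyset$ and $m=\int g$, so that there is only one free boundary. For strictly convex domains they exclude nontransverse intersections and obtain global $C^{1,\alpha}$ regularity. For uniformly convex $C^2$ domains and continuous densities they obtain $C^{1,1-\varepsilon}$ and $W^{2,q}$ regularity. They also show that the map need not be Lipschitz, even for smooth densities.

For *complete* transport between arbitrary convex domains, $C^{1,1-\varepsilon}$ regularity is due to Collins and Tong [CT] for Hölder densities. Chen, Li and X. Wang [CLiW] proved it, together with $W^{2,q}$ regularity, for continuous densities. These theorems do not apply to $U$ and $V$, which need not be convex.

### New results

**Theorem 1.** There are $\alpha=\alpha(n,\kappa)>0$, $C=C(n,\kappa,r_0)$, and convex functions $u,v\in C^1(\mathbb R^n)$ with the following properties.

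1. $[Du]_{C^{0,\alpha}(\mathbb R^n)}+[Dv]_{C^{0,\alpha}(\mathbb R^n)}\le C$.
2. $\gamma=(\mathrm{id},Du)_\#f_m$, and $Du:\overline U\to\overline V$ is a homeomorphism with inverse $Dv$.
3. The set $\Sigma=\{u=|x|^2/2\}\setminus\overline\Lambda$ is a $C^{1,\alpha}_{\rm loc}$ hypersurface without boundary, closed in $\mathbb R^n\setminus\overline\Lambda$, with normal $Du(x)-x$. Moreover $F\setminus\overline\Lambda=\Sigma\cap\Omega$.

**Theorem 2.** If also $f\in C(\overline\Omega)$ and $g\in C(\overline\Lambda)$, then Theorem 1 holds for every $\alpha<1$, with $C$ depending on $\alpha$ and on all the data. Moreover $u\in W^{2,q}(U)$ and $v\in W^{2,q}(V)$ for every $q<\infty$.

**Theorem 3.** In the setting of Theorem 1, let $x_0\in\overline F$.

(a) If $x_0\notin\overline\Lambda$, then $(Du(x_0)-x_0)\cdot(x-x_0)>0$ for some $x\in\Omega$. Thus $x_0$ is not a nontransverse point in the sense of [CM], and $U$ is a Lipschitz domain near $x_0$.

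(b) Suppose $x_0\in\partial\Lambda$ and $\Lambda$ has a unique supporting hyperplane at $x_0$. Then near $x_0$ the set $\overline F$ lies in a Lipschitz graph. It equals that graph near $x_0$ if $x_0\in\Omega$.

(c) There is an example with concentric balls $\Lambda\Subset\Omega$, $f\equiv1$, and $g$ arbitrarily close to $1$, in which $F$ meets $\partial(\Omega\cap\Lambda)$ at a point where $F$ has no tangent hyperplane.

Theorem 1 removes from Indrei's theorem both the singular set and every assumption on the domains beyond convexity. This answers the regularity questions behind Problems 2–4 of [I, §5]. The assertion is that the points of his exceptional set are regular, not that the set as he defines it is empty. Theorem 3(c) supplies the example requested in his Problem 1.

Compared with [CLW2], Theorems 1 and 2 allow two free boundaries, overlapping supports, corners and flat faces. By the example in [CLW2], the range $\alpha<1$ in Theorem 2 is optimal.

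### Method and quoted tools

The main new observation is a dichotomy for a second difference of size $d$ centered at $z$. If the potential at $z$ is within $cd^2$ of the obstacle, the obstacle supplies the required convexity. Otherwise the Monge–Ampère measure is doubling on sections centered at $z$ up to height $cd^4$, even though $U$ is not convex.

The use of centered sections and doubling comes from [C2, CM]. Lemma 5 is a quantitative, two-obstacle version of a volume comparison in [CLW2]. Lemma 6 uses the monotonicity mechanism of [CT] and the counting of bad scales of [CLiW], with a direct argument in place of their blow-up analysis.

Besides Kantorovich duality, we use the following standard facts.

**(T1)** If $w:\mathbb R^n\to\mathbb R$ is convex and its graph contains no line, then for all $z$ and $h>0$ there is an affine $\ell$ with $\ell(z)=w(z)+h$ such that $\{w<\ell\}$ is bounded with barycenter $z$ ([C2]; [CM, Theorem A.7]). A bounded open convex set $S$ with barycenter $0$ satisfies $-S/n\subset S$. After a linear map it satisfies $B_1\subset S\subset B_{C_n}$, and we then call it *normalized*.

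**(T2)** (Alexandrov.) If $S$ is normalized and $w\in C(\overline S)$ is convex and vanishes on $\partial S$, then $|w(x)|^n\le C_n\operatorname{dist}(x,\partial S)\,|\partial w(S)|$.

**(T3)** Let $w$ be convex, with $\min w=0$ and $\{w<1\}$ normalized. If on this set $\det D^2w$ is positive and continuous, with $\sup/\inf\le1+\delta(n,q)$, then $\|D^2w\|_{L^q(\{w<1/2\})}\le C(n,q)$ [C1]. A strictly convex function with $\det D^2w$ bounded between positive constants is in $W^{2,1}_{\rm loc}$ [DF]. Both equations are meant in the Alexandrov sense.

## 2. The potentials

Following [CM], add an isolated point $\infty$ to $\overline\Omega$ with mass $\int g-m$, and one to $\overline\Lambda$ with mass $\int f-m$. Use the cost $|x-y|^2/2$, extended by zero to pairs involving $\infty$. Every coupling puts mass at least $m$ on $\overline\Omega\times\overline\Lambda$, so the natural extension of $\gamma$ is optimal.

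Let $a,b$ be continuous Kantorovich potentials, with $a+b$ at most the cost. Put $\phi=-a-b(\infty)$, $\psi=-b-a(\infty)$ and $\lambda=-a(\infty)-b(\infty)$. Then $\phi,\psi\ge0$ and
$$\phi(x)+\psi(y)+\tfrac12|x-y|^2\ge\lambda\quad\text{on }\overline\Omega\times\overline\Lambda. \tag{2.1}$$
The compact set $\Gamma$ where equality holds contains $\operatorname{spt}\gamma$. We can choose representatives with $f_m\le f$ and $g_m\le g$, such that $f_m=f$ on $\{\phi>0\}$ and $g_m=g$ on $\{\psi>0\}$. Also $\lambda>0$, since otherwise $\gamma$ lies on the diagonal and $m\le\int\min(f,g)$.

Define, on all of $\mathbb R^n$,
$$P_y(x)=\lambda-\psi(y)-\tfrac12|x-y|^2,\qquad \Phi=\max_{y\in\overline\Lambda}P_y,$$
$$P^*_x(y)=\lambda-\phi(x)-\tfrac12|x-y|^2,\qquad \Psi=\max_{x\in\overline\Omega}P^*_x .$$
Replacing $\phi$ by $\Phi_+$, and then $\psi$ by $\Psi_+$, decreases these functions and preserves the properties above. So we may assume $\phi=\Phi_+$ on $\overline\Omega$ and $\psi=\Psi_+$ on $\overline\Lambda$. In particular $\phi,\psi$ are $1$-Lipschitz, $\Phi,\Psi\le\lambda$, and $\Phi\ge\lambda-\psi\ge0$ on $\overline\Lambda$.

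Set
$$u=\Phi+\tfrac12|x|^2,\quad v=\Psi+\tfrac12|y|^2,\quad \hat u=\phi+\tfrac12|x|^2,\quad \hat v=\psi+\tfrac12|y|^2,$$
with $\hat u=+\infty$ outside $\overline\Omega$ and $\hat v=+\infty$ outside $\overline\Lambda$. These functions are convex. The functions $u-\lambda$ and $v-\lambda$ are the Legendre transforms of $\hat v$ and $\hat u$. Hence
$$y\in\partial u(x)\iff x\in\partial\hat v(y)\iff y\in\overline\Lambda\text{ and }\Phi(x)=P_y(x). \tag{2.2}$$
In that case $\Phi-P_y$ is the difference between $u$ and its supporting affine function of slope $y$. Furthermore, $(x,y)\in\Gamma$ if and only if $x\in\overline\Omega$, $\Phi(x)\ge0$ and $y\in\partial u(x)$. The symmetric statements hold for $v$.

Let $Z=\{y\in\overline\Lambda:\psi(y)=0\}$. For $y\in Z$ we have $\Phi(y)=\lambda$ and $y\in\partial u(y)$. Thus, as in [F1], the plan $\gamma+(\mathrm{id},\mathrm{id})_\#(g-g_m)$ lies in the graph of $\partial u$ and has second marginal $g$. Almost every $y$ belongs to $\partial u(x)$ for at most one $x$. So for Borel sets $W$,
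$$\int_{\partial u(W)}g=\int_W(f_m+g-g_m). \tag{2.3}$$
Consequently
$$|\partial u(W)|\ge\kappa^{-2}|W\cap\Omega\cap\{\Phi>0\}|, \tag{2.4}$$
$$|\partial u(W)|\le\kappa^{2}|W\cap\Omega\cap\{\Phi\ge0\}|\quad\text{if }W\cap Z=\emptyset. \tag{2.5}$$

Finally, define
$$\sigma(x)=\sqrt{2(\lambda-\phi(x))}\ \text{ on }\overline\Omega,\qquad \rho(y)=\sqrt{2(\lambda-\psi(y))}\ \text{ on }\overline\Lambda.$$
Both are $1$-Lipschitz. For example, $\sigma$ is the minimum of $\sqrt{2\lambda}$ and the functions $\sqrt{2\psi(y)+|x-y|^2}$. Note that $\{P_y>0\}=B_{\rho(y)}(y)$.

## 3. Proof of Theorem 1

In this section constants depend only on $n,\kappa,r_0$, unless stated otherwise. By convexity, $|\Omega\cap B_t(z)|\ge ct^n$ for $z\in\overline\Omega$ and $t\le1$.

Fix $z\in\Omega$ with $\phi(z)>0$, and $y\in\partial u(z)$. Write
$$\tau=\min(1,\phi(z)),\qquad\sigma=\sigma(z),\qquad w=\Phi-P_y.$$
Then $w$ is convex, $w\ge0=w(z)$, and
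$$w(x)\le\psi(y)+\tfrac12|x-y|^2\ \text{ with equality on }Z,\qquad \sigma^2=2\psi(y)+|z-y|^2. \tag{3.1}$$
Let $K_h=\{\xi:w(z+\xi)\le h,\ w(z-\xi)\le h\}$ and $R(h)=\sup_{K_h}|\xi|$.

**Lemma 1.** (i) $R(1)\le C$.

(ii) Let $0<h\le\tau^2$ and $A\ge1$. If $w\le Ah$ on $B_{\sqrt h/A}(z)$, then $R(Ah)\le C_A\sqrt h$.

*Proof.* For $y'\in\overline\Lambda$ we have $P_{y'}(z)\ge P_y(z)-3/2$, so $u(z+\xi)\ge u(z)+y'\cdot\xi-3/2$. Hence $w(z+\xi)+w(z-\xi)\ge2r_0|\xi|-3$. This proves (i), and shows that the graph of $w$ contains no line.

For (ii), put $t=\sqrt h/A$, so that $B_t\subset K_{Ah}$. Let $x\in B_{t/2}(z)$, $\zeta\in\partial w(x)$ and $\xi\in K_{Ah}$. Convexity gives $w(x\pm\xi/2)\le Ah$, so $|\zeta\cdot\xi|\le2Ah$. In particular $|\zeta|\le2Ah/t$. Since $t\le\tau$, we have $\Phi>0$ on $\Omega\cap B_{t/2}(z)$. By (2.4),
$$ct^n\le|\partial w(B_{t/2}(z))|\le C\,(Ah/t)^{n-1}\,Ah/|\xi| .$$
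Thus $|\xi|\le C_A\sqrt h$. ∎

Let $S_h=\{w<\ell_h\}$ be the section of height $h$ centered at $z$, given by (T1). If $x\in S_h$, then $x^-:=z-(x-z)/n\in S_h$, so $\ell_h(x^-)\ge0$. Therefore
$$0\le w\le\ell_h\le(n+1)h\ \text{ on }S_h,\qquad (S_h-z)/n\subset K_{(n+1)h}. \tag{3.2}$$

**Lemma 2.** Let $h_1=c\min(\tau,\sigma)^2$ with $c$ small. For $0<h\le h_1$,
$$|\partial u(S_h)|\le2^n\kappa^4\,\big|\partial u\big(\tfrac12(z+S_h)\big)\big| .$$

*Proof.* Suppose first that there is $x\in S_h\cap Z$. By (3.1) and (3.2),
$$\psi(y)+\tfrac12|x-y|^2\le(n+1)h.$$
By (3.1) again, $w\le(2n+3)h$ on $B_{\sqrt h}(x)$. Since $z=(x+nx^-)/(n+1)$, the same bound holds on $B_{\sqrt h/(n+1)}(z)$. Lemma 1(ii) and (3.2) give $|x-z|\le C\sqrt h$. Hence $\sigma^2=2\psi(y)+|z-y|^2\le Ch$, which is impossible for small $c$. So $S_h\cap Z=\emptyset$.

Now let $x\in S_h\cap\Omega$ with $\Phi(x)\ge0$. Then $P_y(x)\ge-w(x)\ge-(n+1)h$. Since $P_y$ is concave and $h\le c\,\phi(z)$,
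$$\Phi\Big(\frac{z+x}2\Big)\ge P_y\Big(\frac{z+x}2\Big)\ge\frac{\phi(z)-(n+1)h}2>0 .$$
So $x\mapsto(z+x)/2$ maps $S_h\cap\Omega\cap\{\Phi\ge0\}$ into $\Omega\cap\{\Phi>0\}$. The lemma follows from (2.4) and (2.5). ∎

**Lemma 3.** There is $\beta=\beta(n,\kappa)\in(0,\frac12]$ such that $R(h)\le C(h/h_1)^\beta R(h_1)$ for $0<h\le h_1$.

*Proof.* Normalize $S_h$. By (3.2), the slopes of $w$ on the half-size section are at most $C_nh$. Lemma 2, which is affine invariant, then gives $|\partial w(S_h)|\le C(n,\kappa)h^n$. By (T2), there is $\theta_0=\theta_0(n,\kappa)\in(0,1)$ such that
$$(\ell_h-w)\big(z+\theta_0(x-z)\big)\le h/2\qquad\text{for all }x\in\partial S_h .$$
This conclusion is also affine invariant, and we return to the original coordinates.

Fix a unit vector $e$. Put $r_\pm(H)=\sup\{t:w(z\pm te)\le H\}\in(0,\infty]$. Then $r=\min(r_+,r_-)$ is the radial function of $K_H$ in the direction $e$.

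Given $H\le h_1$, let $h=H/(n+1)$. Choose a sign $s$ such that $\ell_h$ is nondecreasing in the direction $se$, and choose $b>0$ with $z+bse\in\partial S_h$. Then $w(z+\theta_0bse)\ge h/2$, so $r_s(h/2)\le\theta_0b$. By (3.2), $b\le\min(r_s(H),nr(H))$. With $L=2(n+1)$, we obtain
$$r_s(H/L)\le\theta_0\min\big(r_s(H),\,nr(h_1)\big)$$
for at least one sign $s$. Hence the product $J(H)=\prod_\pm\min(r_\pm(H),nr(h_1))$ satisfies $J(H/L)\le\theta_0J(H)$. Since $r(H)^2\le J(H)\le n^2r(h_1)^2$, iteration gives
$$r(L^{-k}h_1)\le n\,\theta_0^{k/2}\,r(h_1).$$
This proves the lemma. ∎

**Proposition 4.** Let $p=4+1/\beta$. For distinct $x_1,x_2\in\overline\Omega$ put
$$d=|x_1-x_2|,\qquad\Delta=\hat u(x_1)+\hat u(x_2)-2\hat u\Big(\frac{x_1+x_2}2\Big).$$
Then
$$\Delta\ge c\,d^p\qquad\text{and}\qquad \Delta\ge c_\lambda\frac{d^p}{(d+\sigma(x_1))^{p-2}}, \tag{3.3}$$
where $c_\lambda$ depends also on $\lambda$.

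*Proof.* By continuity we may assume $x_1,x_2\in\Omega$. Write $x_{1,2}=z\pm\xi$. If $\phi(z)\le|\xi|^2/4$, then $\Delta\ge|\xi|^2-2\phi(z)\ge|\xi|^2/2$, and both estimates hold.

Otherwise Lemmas 1–3 apply at $z$, with $\tau\ge|\xi|^2/4$. Since $\hat u\ge u$ with equality at $z$, we have $\Delta\ge w(z+\xi)+w(z-\xi)$. So $|\xi|\le R(h)$ for every $h>\Delta$.

If $\sigma\ge\tau$, Lemmas 1(i) and 3 give
$$R(h)\le C(h/\tau^2)^\beta\qquad(0<h\le\tau^2). \tag{3.4}$$
If $\sigma<\tau$, note that $w(x)\le\sigma^2+|x-z|^2$ by (3.1). Lemmas 1(ii) and 3 then give, for $h>0$,
$$R(h)\le C\sqrt h\quad(\sigma^2\le h\le\tau^2),\qquad R(h)\le C\sigma(h/\sigma^2)^\beta\quad(h\le\sigma^2). \tag{3.5}$$
These bounds again imply (3.4). Thus $\Delta\ge c\tau^2|\xi|^{1/\beta}\ge cd^p$.

For the second estimate, note that $\sigma=\sigma(z)\le d+\sigma(x_1)$, and put $\tau_0=\min(1,\lambda/2)$. If $\sigma\ge\tau_0$, the second estimate follows from the first. If $\sigma<\tau_0$, then $\phi(z)\ge\lambda/2$, so $\sigma<\tau_0\le\tau$. Now (3.5) gives $\Delta\ge\min(\tau_0^2,\ cd^2,\ cd^p\sigma^{2-p})$, with the last entry omitted if $\sigma=0$. This suffices. ∎

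**Proof of Theorem 1.** Let $x_i\in\partial v(y_i)$ for $i=1,2$. Then $y_i\in\partial\hat u(x_i)$, so
$$2\Delta\le(x_1-x_2)\cdot(y_1-y_2). \tag{3.6}$$
By (3.3), $|x_1-x_2|\le C|y_1-y_2|^\alpha$ with $\alpha=1/(p-1)$. This and the symmetric estimate prove part 1. The second estimate in (3.3), applied to $\hat v$, gives in the same way
$$|Du(x)-Du(x')|\le C_\lambda\Big(|x-x'|+\rho(Du(x'))^{1-\alpha}|x-x'|^\alpha\Big) \tag{3.7}$$
for all $x,x'\in\mathbb R^n$.

Outside $\overline\Lambda$ we have $|D\Phi(x)|=|Du(x)-x|\ge\operatorname{dist}(x,\Lambda)>0$. The implicit function theorem gives the regularity of $\Sigma$.

It remains to identify $U$. On $\Lambda\cap\{\Phi=0\}$ the function $\Phi$ has a local minimum, so $Du=\mathrm{id}$. Also $\psi=\lambda$ there, so (2.3) gives $f_m=g$ almost everywhere on this set. Hence $f_m\ge\kappa^{-1}$ almost everywhere on the open set
$$U'=\Omega\cap(\{\Phi>0\}\cup\Lambda).$$
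Outside $U'$ we have $f_m=0$ almost everywhere, because $\Sigma\cup\partial\Lambda$ is null. So $\operatorname{spt}f_m=\overline{U'}$.

If $x\in\partial\Lambda$ and $\Phi(x)=0$, then $\psi(x)=\lambda$ and $x\in\partial\hat v(x)$. For an inner unit normal $\nu$ of $\Lambda$ at $x$ and $t\ge0$, it follows that $x-t\nu\in\partial\hat v(x)$. Thus
$$\rho(x)=0,\qquad Du(x-t\nu)=x,\qquad\Phi(x-t\nu)=-t^2/2. \tag{3.8}$$
So every point of $\Omega\cap\{\Phi=0\}\setminus\Lambda$ is a limit both of points of $U'$ and of points where $\Phi<0$. Therefore
$$U=U',\qquad F=\Omega\cap\{\Phi=0\}\setminus\Lambda,$$
which proves part 3. Finally, $y=Du(x)$ and $x=Dv(y)$ on $\operatorname{spt}\gamma$, whose projections are $\overline U$ and $\overline V$. This proves part 2. ∎

*Remark.* Under the hypotheses of [I, Theorem 4.9], part 3 covers all of $\overline F\setminus\partial(\Omega\cap\Lambda)$. If $\Omega\cap\Lambda\ne\emptyset$, then $\overline F\cap\overline\Lambda\subset\partial(\Omega\cap\Lambda)$. If $\Omega\cap\Lambda=\emptyset$ and $\partial\Lambda$ is $C^1$, then $\overline F\cap\overline\Lambda=\emptyset$. Indeed, at a point $x$ of this set, $\nu$ would be an outer normal of $\Omega$. Then $Dv(x+t\nu)=x$, while $x+t\nu\in V$ for small $t>0$, contradicting part 2.

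## 4. Proof of Theorem 3

From now on constants may depend on all the data, but not on the base point.

**Lemma 5.** For all $(x_0,y_0)\in\Gamma$,
$$a:=\max_{\overline\Omega}P_{y_0}\ge c\,\rho(y_0)^2,\qquad b:=\max_{\overline\Lambda}P^*_{x_0}\ge c\,\sigma(x_0)^2 .$$

*Proof.* We have $a\ge P_{y_0}(x_0)=\phi(x_0)\ge0$, and likewise $b\ge\psi(y_0)\ge0$.

Suppose $a=b=0$. Then $|x_0-y_0|^2=2\lambda$, and each of $x_0,y_0$ is the nearest point of its closed domain to the other. By convexity, $\operatorname{dist}(\Omega,\Lambda)=\sqrt{2\lambda}>0$. Every $(x,y)\in\Gamma$ has $|x-y|\le\sqrt{2\lambda}$, so $x\in\partial\Omega$. This contradicts $m>0$. By compactness, $\max(a,b)\ge c_0$ on $\Gamma$ for some $c_0\in(0,1)$.

By symmetry it suffices to estimate $a$. Since $\rho^2\le2\lambda$, we may assume $a<c_0\le b$. The convex set $\Lambda\cap\{P^*_{x_0}>0\}$ then has measure at least $c$ and contains $y_0$ in its closure. On this set $g_m=g$. Hence
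$$\gamma\{|y-y_0|\le t\}\ge ct^n\qquad(0<t\le1).$$

Let $\bar x$ be the point of $\overline\Omega$ nearest to $y_0$, and let $\delta=|\bar x-y_0|$. Then $\rho(y_0)^2=2a+\delta^2$, so we may assume $\delta>0$. For $x\in\overline\Omega$,
$$a-P_{y_0}(x)=\tfrac12|x-\bar x|^2+(x-\bar x)\cdot(\bar x-y_0),$$
and both terms on the right are nonnegative. Take $\sqrt a<t\le1$. Then $|x_0-\bar x|\le2t$.

For $(x,y)\in\Gamma$, convexity of $u$ gives $0\le\Phi(x)\le P_{y_0}(x)+(x-x_0)\cdot(y-y_0)$. If also $|y-y_0|\le t$, we get
$$\tfrac12|x-\bar x|^2+(x-\bar x)\cdot(\bar x-y_0)\le3t^2+t|x-\bar x| .$$
Thus $|x-\bar x|\le4t$, and $x$ lies in a fixed slab of width $7t^2/\delta$. Comparing masses gives $ct^n\le Ct^{n+1}/\delta$. Letting $t\downarrow\sqrt a$ yields $\delta^2\le Ca$. ∎

**Proof of (a).** Let $y_0=Du(x_0)$. Then $(x_0,y_0)\in\Gamma$ and $\rho(y_0)=|x_0-y_0|>0$. Lemma 5 gives $x\in\Omega$ with $|x-y_0|<|x_0-y_0|$, and hence $(y_0-x_0)\cdot(x-x_0)>0$. Near $x_0$, both $\Omega$ and $\{\Phi>0\}$ are stable under small translations in directions close to $x-x_0$. So their intersection is locally a Lipschitz epigraph. ∎

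**Proof of (b).** Let $e_0$ be the inner unit normal of $\Lambda$ at $x_0$, and let $\eta>0$ be small. Choose a small ball $B$ centered at $x_0$ in which all inner unit normals of $\Lambda$ are within $\eta$ of $e_0$. Let $e$ be a unit vector with $|e-e_0|<\eta$. Within $B$, moving from a point of $\overline\Lambda$ in the direction $e$ leads into $\Lambda$. We need two facts.

*First, $D\Phi(x)\cdot e>0$ for $x\in\Sigma\cap\overline\Omega\cap B$.* Let $\bar y$ be the point of $\overline\Lambda$ nearest to $x$, and put $d=|x-\bar y|$ and $\nu=(\bar y-x)/d$. Then $\Psi(\bar y)\ge P^*_x(\bar y)=\lambda-d^2/2>0$. So $x'=Dv(\bar y)$ satisfies $(x',\bar y)\in\Gamma$ and $|x'-\bar y|\le\rho(\bar y)\le d$. By (3.7), $|Du(x)-\bar y|\le Cd$, and hence $|D\Phi(x)|\le Cd$. Since $Du(x)\in\overline\Lambda$, we also have $D\Phi(x)\cdot\nu\ge d$. Thus $D\Phi(x)\cdot e\ge d-2C\eta d>0$.

*Second, if $x\in\partial\Lambda\cap B$ and $\Phi(x)=0$, then $\Phi(x-te)<0$ for $t>0$.* Apply (3.7) with $x'=x-t\nu$ as in (3.8). It gives $(\Phi-P_x)(x-te)\le Ct^2|e-\nu|^2$. So $\Phi(x-te)\le-t^2/2+C\eta^2t^2<0$.

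Now suppose that $x_1$ and $x_2=x_1+te$, with $t>0$, both lie in $\overline F\cap B$. Since $x_2\notin\Lambda$, the segment $[x_1,x_2)$ lies in $\overline\Omega\setminus\overline\Lambda$. By the first fact, $\Phi>0$ on $(x_1,x_2)$. But one of the two facts applies at $x_2$ and gives $\Phi<0$ just before $x_2$. This is a contradiction.

So no chord of $\overline F\cap B$ has direction within $\eta$ of $e_0$. Hence this set lies in a Lipschitz graph over $e_0^\perp$. If $x_0\in\Omega$, every nearby line parallel to $e_0$ passes from $\{\Phi<0\}$ to $\Lambda$ inside $\Omega\cap B$, by (3.8). Each such line therefore meets $F$. ∎

**Proof of (c).** We drop the normalization of the diameter and take $\Lambda=B_1$, $\Omega=B_2$, $f=1$. Fix a unit vector $y_0$ and a small $\varepsilon>0$. On $\overline{B_1}$ put $r=|y-y_0|$ and $t=(1-|y|^2)/2$, so that $0\le t\le r\le2$. Define
$$a=\tfrac12\varepsilon r^2+r\sqrt{1-\varepsilon^2+\tfrac14\varepsilon^2r^2},\qquad k=\tfrac12\varepsilon^2r^2+\varepsilon ta .$$
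Then $a^2-\varepsilon r^2a=(1-\varepsilon^2)r^2$ and $a\ge r/2$. Also $|Da|\le C$ and $|D^2a|\le C/r$. So $k\in C^{1,1}(\overline{B_1})$ with norm at most $C\varepsilon$, and
$$Dk=\varepsilon^2(y-y_0)-\varepsilon ay+\varepsilon t\,Da.$$
Using $(y-y_0)\cdot y=r^2/2-t$ and $|y|^2=1-2t$, we find $|Dk|^2=\varepsilon^2r^2+O(\varepsilon^2tr)$. Hence
$$k-\tfrac12|Dk|^2=\varepsilon ta+O(\varepsilon^2tr),$$
which is positive in $B_1$ and zero on $\partial B_1$.

The map $T=\mathrm{id}-Dk$ is bi-Lipschitz from $\overline{B_1}$ into $B_2$. Let $g=\det DT=1+O(\varepsilon)$ on $B_1$, let $m=\int g$, and let $\gamma=(T,\mathrm{id})_\#g$. The first marginal of $\gamma$ is the indicator of $T(B_1)$.

To prove that $\gamma$ is optimal, put $\Phi(x)=\max_{|y|\le1}\big(k(y)-\frac12|x-y|^2\big)$. The function being maximized is concave in $y$. If $x=T(y)$ with $y\in B_1$, the maximum is attained at $y$ and is positive. If $x\notin T(B_1)$, it is attained at some $y\in\partial B_1$, where $x-y=sy-Dk(y)$ with $s\ge0$. Since $Dk\cdot y\le0$ on $\partial B_1$, we get $|x-y|\ge|Dk(y)|$, and so $\Phi(x)\le0$.

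Every admissible $\gamma'$ has second marginal $g$. Therefore
$$\int\tfrac12|x-y|^2d\gamma'\ge\int kg-\int_\Omega\Phi_+,$$
with equality for $\gamma$. So $\gamma$ is optimal. Its cost is positive, which gives $m>\int\min(f,g)$.

The free boundary is $T(\partial B_1)$. On $\partial B_1$,
$$T(y)-y_0=(1-\varepsilon^2)(y-y_0)+\varepsilon\sqrt{1-\varepsilon^2}\;r\,y_0+O(r^2).$$
So $y_0\in F\cap\partial\Lambda$, and the tangent cone of $F$ at $y_0$ is
$$\big\{\xi+\varepsilon(1-\varepsilon^2)^{-1/2}|\xi|\,y_0:\ \xi\perp y_0\big\}.$$
This is not a hyperplane. ∎

## 5. A decay lemma

The densities in the next lemma may vanish on a small proportion of each sublevel set. This is what allows us to apply it across a free boundary.

Let $X,X^*$ be bounded open convex sets whose closures contain $0$. Let $E,E^*$ be continuous convex functions on these closures, zero at $0$ and positive elsewhere, with
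$$E(x)+E^*(y)\ge x\cdot y.$$
Let $\gamma$ be a measure on $X\times X^*$, concentrated where equality holds, whose marginals have Borel densities $\mu,\mu^*\le\kappa$. Put $A_h=\{x\in X:E\le h\}$, and define $A_h^*$ similarly.

**Lemma 6.** For every $\varepsilon\in(0,\frac12)$ there is $\omega=\omega(n,\varepsilon)>0$ with the following property. Suppose that $|A_{h_0}|\ge\delta h_0^{n/2}$ and that, for all $0<h\le h_0$,
$$\sup_{A_h}\mu\ge\kappa^{-1},\qquad\int_{A_h}\mu\ge(1-\omega)\,|A_h|\sup_{A_h}\mu. \tag{5.1}$$
Suppose also that (5.1) holds for $A_h^*,\mu^*$. Then
$$\operatorname{diam}A_h\le C(n,\kappa,\varepsilon,\delta)\,(h/h_0)^{1/2-\varepsilon}\operatorname{diam}A_{h_0}\qquad(0<h\le h_0),$$
and the same holds for $A_h^*$.

*Proof.* **Step 1: radial derivatives.** Let $Q(x)$ be the right derivative of $s\mapsto E(sx)$ at $s=1$. Let $a(x)\ge0$ be the second derivative at $s=1$, which exists almost everywhere. Define $Q^*(y)$ and $a^*(y)$ similarly.

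For $\gamma$-almost every $(x,y)$, the function $E(sx)+E^*(ty)-st\,x\cdot y$ has a minimum at $s=t=1$. The first and second order conditions give $Q=Q^*=x\cdot y$ and $aa^*\ge Q^2$. So
$$\vartheta=\frac Q{Q+a},\qquad\vartheta^*=\frac Q{Q+a^*}$$
are positive and satisfy $\vartheta+\vartheta^*\le1$. It follows that
$$\frac1\vartheta+\frac1{\vartheta^*}\ge\frac1{\vartheta(1-\vartheta)}\ge4+4(2\vartheta-1)^2. \tag{5.2}$$

**Step 2: mass bounds.** Let $D_h=\{x\in X:Q\le h\}$. Convexity gives $\frac12A_h\subset D_h\subset A_h$. The function
$$M(h)=\gamma\{x\cdot y\le h\}=\int_{D_h}\mu$$
is continuous, because $Q$ is strictly increasing on rays. Define $\eta$ by $1+\eta=(1-2^n\omega)^{-1}$, and take $\omega$ so small that $0<\eta\le1$. Since $|A_h|\le2^n|D_h|$, (5.1) implies
$$|D_h|\sup_{A_h}\mu\le(1+\eta)M(h), \tag{5.3}$$
and likewise for the starred quantities. In particular $M(h_0)\ge ch_0^{n/2}$.

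Let $A'$ be the dilation of $A_h$ by $\frac12$ about its barycenter. Since $0\le E\le h$ on $A_h$, normalizing $A_h$ shows that $|\partial E(A')|\le Ch^n/|A_h|$. By (5.1),
$$c|A_h|\le\int_{A'}\mu\le\kappa|\partial E(A')|.$$
Therefore $M(h)\le\kappa|A_h|\le Ch^{n/2}$. The rest of the proof is symmetric in the two sides.

**Step 3: the average defect is small.** For directions $e$ whose ray meets $X$, let $r(h,e)$ be the radial function of $D_h$. Since $Q(te)/t$ is nondecreasing in $t$, the function $\log r$ is nondecreasing and $1$-Lipschitz in $\log h$. Put
$$\theta(h,e)=\frac{\partial\log r}{\partial\log h}\in[0,1],\qquad d\pi_h=\frac{r(h,e)^n\,de}{n|D_h|}.$$
Each $\pi_h$ is a probability measure. The function $r(\cdot,e)$ is the generalized inverse of $t\mapsto Q(te)$, and $t\,\partial_tQ(te)=Q+a$ almost everywhere. So $\theta(Q(x),x/|x|)=\vartheta(x)$ for almost every $x$. Polar coordinates and the substitution $t=r(h,e)$ give, for Borel $G\ge0$,
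$$\int_XG\Big(Q,\frac x{|x|}\Big)dx=\iint G(h,e)\,\theta\,r^n\,de\,\frac{dh}h. \tag{5.4}$$

Fix $h'<h_0$ and let $l=\log(h_0/h')$. Let $\Pi$ be the measure $d\pi_h\,dh/h$ restricted to $h'<h\le h_0$; it has mass $l$. Let
$$d\tilde\gamma=\frac{\mathbf 1_{\{h'<Q\le h_0\}}}{nM(Q)}\,d\gamma .$$
By Step 2, the mass of $\tilde\gamma$ is $\frac1n\log\frac{M(h_0)}{M(h')}\ge\frac l2-C$. Since $x\in A_{Q(x)}$, (5.3) and (5.4) give
$$\int G\Big(Q,\frac x{|x|}\Big)d\tilde\gamma\le(1+\eta)\int G\,\theta\,d\Pi. \tag{5.5}$$

Taking $G=\theta^{-1}\mathbf 1_{\{\theta>0\}}$ gives $\int\vartheta^{-1}d\tilde\gamma\le(1+\eta)l$. The same holds for $\vartheta^*$. By (5.2),
$$\int(2\vartheta-1)^2d\tilde\gamma\le\tfrac12\eta l+C .$$
Next take $G=\min(1,1/(2\theta))$ in (5.5), and use
$$\min\Big(1,\frac1{2\vartheta}\Big)\ge1-|2\vartheta-1|\ge1-\sqrt\eta-\frac{(2\vartheta-1)^2}{\sqrt\eta}.$$
This gives $(1+\eta)\int\min(\theta,\frac12)\,d\Pi\ge(\frac12-\sqrt\eta)\,l-C_\eta$. Hence
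$$\int\big(\tfrac12-\theta\big)_+d\Pi\le2\sqrt\eta\;l+C_\eta. \tag{5.6}$$

**Step 4: counting scales.** Choose $L>1$ with $3n2^{n+1}\le L^{\varepsilon/2}$. Take $h'=L^{-k}h_0$, and divide $(h',h_0]$ into $k$ blocks of the form $(H/L,H]$. Call a block *good* if it contributes at most $L^{-n}/2$ to the integral in (5.6). Choose $\omega$ so small that $4L^n\sqrt\eta\log L\le\varepsilon$. Then all but at most $\varepsilon k+C$ blocks are good.

For $h$ in a block we have $\pi_h\ge L^{-n}\pi_{H/L}$. If the block is good, Chebyshev's inequality gives a set of directions, of $\pi_{H/L}$-measure at least $\frac12$, on which
$$\int_{H/L}^H\big(\tfrac12-\theta\big)_+\frac{dh}h\le1.$$
In these directions $r(H/L,e)\le3L^{-1/2}r(H,e)$. So at least half of the volume of $D_{H/L}$ lies in $3L^{-1/2}D_H$, and
$$|A_{H/L}\cap3L^{-1/2}A_H|\ge2^{-n-1}|A_{H/L}| .$$
The cross-sections of a convex body $A$ orthogonal to a diameter have area at most $n|A|/\operatorname{diam}A$. Applying this to $A_{H/L}$ gives
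$$\operatorname{diam}A_{H/L}\le3n2^{n+1}L^{-1/2}\operatorname{diam}A_H\le L^{-(1-\varepsilon)/2}\operatorname{diam}A_H .$$
On the other blocks use $A_{H/L}\subset A_H$. Since $(1-\varepsilon)^2/2\ge\frac12-\varepsilon$, multiplying these inequalities proves the lemma. ∎

## 6. Proof of Theorem 2

### The Hölder estimate

Here $\alpha$ and $p$ still denote the exponents from Section 3. Fix $(x_0,y_0)\in\Gamma$, and write $\rho=\rho(y_0)$, $\sigma=\sigma(x_0)$ and $s=\min(\rho,\sigma)$. Put
$$E=\phi-P_{y_0}\ \text{ on }\overline\Omega,\qquad E^*=\psi-P^*_{x_0}\ \text{ on }\overline\Lambda .$$
These are $\hat u$ and $\hat v$ minus supporting affine functions at $x_0$ and $y_0$. By (2.1),
$$E(x)+E^*(y)\ge(x-x_0)\cdot(y-y_0),$$
with equality on $\Gamma$. Also $E(x)$ dominates the second difference $\Delta$ with endpoints $x_0,x$. So by (3.3) the sublevel sets $A_h$ have diameter at most $Ch^{1/p}$, and the same holds for $A_h^*$. After translations we are in the setting of Section 5, with $\mu=f_m$ and $\mu^*=g_m$.

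We claim that for every $\varepsilon\in(0,\frac12)$ and all $h>0$,
$$\operatorname{diam}A_h+\operatorname{diam}A^*_h\le C_\varepsilon\sqrt h\,\max(1,s^2/h)^\varepsilon. \tag{6.1}$$
By symmetry we may assume $s=\rho\le\sigma$.

If $h\ge\rho^2$, then $A_h\subset\{P_{y_0}\ge-h\}\subset\overline B_{\sqrt{3h}}(y_0)$. The second estimate in (3.3), for $\hat v$, gives $\operatorname{diam}A_h^*\le C\sqrt h$. This proves (6.1) for $h\ge\rho^2$, and so for all $h$ if $\rho=0$.

If $\rho>0$, it now suffices to verify the hypotheses of Lemma 6 with $h_0=\iota\rho^2$, where $\iota$ and $\delta$ are independent of the base point.

On $\overline\Omega\cap\overline B_\rho(y_0)$ we have $\Phi\ge P_{y_0}\ge0$, so $E=\Phi-P_{y_0}$. By (3.7),
$$E(x)\le C\rho^{1-\alpha}|x-x_0|^{1+\alpha}\quad\text{on }\overline\Omega\cap\overline B_\rho(y_0). \tag{6.2}$$
Lemma 5 gives $\bar x\in\overline\Omega$ with $P_{y_0}(\bar x)\ge c\rho^2$. Then $B_{c\rho}(\bar x)\subset B_\rho(y_0)$, so $|A_{C\rho^2}|\ge c\rho^n$. By convexity $|A_{h_0}|\ge c\iota^n\rho^n$. This is the required volume bound.

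For $h\le h_0$, let
$$x_t=x_0+t(\bar x-x_0),\qquad t=c(h/\rho^2)^{1/(1+\alpha)}.$$
By (6.2), $E(x_t)\le h$. By concavity, $P_{y_0}(x_t)\ge ct\rho^2\ge Nh$, where $N=c\,\iota^{-\alpha/(1+\alpha)}$ is large when $\iota$ is small. Since $P_{y_0}\ge-h$ on $A_h$,
$$\Big(1-\frac1N\Big)A_h+\frac1Nx_t\subset A_h\cap\{P_{y_0}>0\}.$$
Thus $f_m=f$ on a proportion at least $(1-1/N)^n$ of $A_h$. The same argument applies to $A_h^*$, because $h\le\iota\sigma^2$.

Both sets have diameter at most $C\iota^{1/p}$, and $f,g$ are uniformly continuous. So (5.1) holds on both sides once $\iota$ is small. This proves (6.1).

After renaming $\varepsilon$, (6.1) says that for every $\varepsilon\in(0,1)$,
$$E(x)\ge c_\varepsilon|x-x_0|^2\min\Big(1,\frac{|x-x_0|}s\Big)^{\varepsilon},\qquad E^*(y)\ge c_\varepsilon|y-y_0|^2\min\Big(1,\frac{|y-y_0|}s\Big)^{\varepsilon}. \tag{6.3}$$
The minima are read as $1$ when $s=0$.

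Consider again a second difference $\Delta$ of $\hat u$ with endpoints $z\pm\xi$. If $\phi(z)=0$, then $\Delta\ge|\xi|^2$. Otherwise $(z,Du(z))\in\Gamma$, and with this base point
$$\Delta=E(z+\xi)+E(z-\xi)\ge c_\varepsilon|\xi|^{2+\varepsilon},$$
since $s\le\sqrt{2\lambda}$. By (3.6), $Dv\in C^{0,1/(1+\varepsilon)}(\mathbb R^n)$. The same holds for $Du$, and the regularity of $\Sigma$ follows as before.

### The Sobolev estimate

On $U$ the function $u=\hat u$ is strictly convex. By (2.3), $\det D^2u$ is bounded between positive constants there. So $u\in W^{2,1}_{\rm loc}(U)$ by (T3).

On the contact set $\mathcal C=\{x\in U:\Phi(x)\in\{0,\lambda\}\}$ we have $Du=\mathrm{id}$, so $D^2u=I$ almost everywhere on $\mathcal C$. On the open set $U_0=U\setminus\mathcal C$, (2.3) gives $\det D^2u=f/g(Du)$, which is uniformly continuous.

Fix $x_0\in U_0$ and $y_0=Du(x_0)$. Put $d=\operatorname{dist}(x_0,\partial U_0)$ and $d_0=\operatorname{dist}(x_0,\partial U)\le1$. We claim that
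$$s\le Cd/d_0 .$$
This is clear if $d=d_0$. Otherwise some $x_1\in\mathcal C$ has $|x_1-x_0|=d$. If $\Phi(x_1)=\lambda$, then $\sigma(x_0)\le d$. If $\Phi(x_1)=0$, then $Du(x_1)=x_1$ and $\rho(x_1)=0$, so (3.7) gives $\rho(y_0)\le|y_0-x_1|\le Cd$. This proves the claim.

Let $|x-x_0|=td$ with $0<t<1$, and let $y=Du(x)$. Then $E(x)+E^*(y)\le td\,|y-y_0|$. The second inequality in (6.3) therefore gives $|y-y_0|\le Ctd\max(1,s/(td))^\varepsilon$. Together with the first inequality and the claim, this yields
$$c\,d^2t^{2+\varepsilon}d_0^{\varepsilon}\le E(x)\le C\,d^2t^{2-\varepsilon}d_0^{-\varepsilon}.$$

Take $h=c'd^2d_0^\varepsilon$ with $c'$ small. Then the section $\{E<h\}$ lies in $B_{d/2}(x_0)$ and is small enough for the oscillation condition in (T3). The section $\{E<h/2\}$ contains a ball $B$ centered at $x_0$ of radius $c''d\,d_0^{2\varepsilon}$. Normalizing the section and applying (T3) gives
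$$\int_B|D^2u|^q\le C\Big(\frac h{d^2d_0^{4\varepsilon}}\Big)^qd^n\le C\int_B\operatorname{dist}(x,\partial U)^{-(3q+2n)\varepsilon}dx .$$
By the Besicovitch covering theorem,
$$\int_{U_0}|D^2u|^q\le C\int_U\operatorname{dist}(x,\partial U)^{-(3q+2n)\varepsilon}dx. \tag{6.4}$$

It remains to show that the right side is finite for small $\varepsilon$. We prove that, for small $t$,
$$|\{x\in U:\operatorname{dist}(x,\partial U)<t\}|\le Ct^{1/4}.$$
The points within $t^{1/4}$ of $\partial\Omega\cup\partial\Lambda$ have measure at most $Ct^{1/4}$. Every other point of the set is within $t$ of $F$ and at distance at least $t^{1/4}$ from $\Lambda$. At such a point $0\le\Phi\le t$ and $|D\Phi|\ge t^{1/4}$.

Cover these points by at most $Ct^{-n/2}$ balls of radius $c\sqrt t$ centered at such points. Since $Du\in C^{0,1/2}$, on each ball some fixed directional derivative of $\Phi$ is at least $t^{1/4}/2$. So $\{0\le\Phi\le t\}$ meets each ball in measure at most $Ct^{(n-1)/2}t^{3/4}$. Summing gives the bound.

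Choosing $(3q+2n)\varepsilon<\frac14$ in (6.4) gives $u\in W^{2,q}(U)$. The proof for $v$ is symmetric. ∎
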